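# The limit shape of first-passage percolation is $C^1$ in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the time constant of i.i.d. first-passage percolation on $\mathbb Z^d$ is continuously differentiable for every $d\ge2$, with a logarithmic modulus of continuity for its gradient. The weights may be exponential, uniform, Gamma, or have any log-concave density. We deduce, with no curvature assumption, that the perimeter and the number of holes of the growing ball are of order exactly $t^{d-1}$ at all large times, and that planar holes have diameter $O(\log t)$.

## 1. Introduction

Let $d\ge2$ and give the edges of $\mathbb Z^d$ i.i.d. nonnegative weights $\tau_e$. Let $T(\gamma)$ be the total weight of a path $\gamma$, let $T(x,y)$ be the induced metric, and put $B(t)=\{x:T(0,x)\le t\}$. The *time constant* $g(x)=\lim_n T(0,\lfloor nx\rfloor)/n$ is a norm, and $\{g\le1\}$ is the *limit shape* [CD, Ke]. We assume throughout:

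**(A)** The weights have no atoms and are distributed as $\varphi(Z)$, where $Z$ is standard Gaussian, $\varphi:\mathbb R\to[0,\infty)$ is nondecreasing, and $\varphi(z)-\kappa z^2/2$ is concave for some $\kappa>0$.

Every Gamma law and every log-concave density on $[0,\infty)$ satisfies (A); see the Appendix. Exponential weights give the Richardson model, which is the bond version of the Eden model.

### Results

**Theorem 1.** For every $d\ge2$, $g$ is continuously differentiable on $\mathbb R^d\setminus\{0\}$. Moreover, there are $\alpha,C>0$ such that, with $\omega(\delta)=(\log(2+1/\delta))^{-\alpha}$,
$$|\nabla g(x)-\nabla g(y)|\le C\,\omega(|x-y|/|x|)\qquad(x,y\ne0).$$
In particular, the limit shape has a $C^1$ boundary and is not a polytope.

The modulus of continuity lets us carry the shape theorem down to the lattice scale.

**Theorem 2.** There is a stationary random field $\lambda(x)$, with $\mathbb P(\lambda(0)>n)\le Ce^{-cn}$, that has the following property. For each $\delta>0$ there is a constant $C_\delta$ such that almost surely
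$$|T(o,x+y)-T(o,x)-\nabla g(x-o)\cdot y|\le\delta|y|$$
for all $o,x,y\in\mathbb Z^d$ with $C_\delta\lambda(x)\le|y|\le|x-o|/C_\delta$.

A *hole* is a bounded component of $\mathbb Z^d\setminus B(t)$. Let $N(t)$ be the number of holes, $M(t)$ the largest volume of a hole, and $\partial_eB(t)$ the edge boundary of $B(t)$.

**Theorem 3.** Almost surely, for all large $t$:

- (a) $ct^{d-1}\le N(t)\le\#\partial_eB(t)\le Ct^{d-1}$.
- (b) Every hole of $B(t)$ is contained in $B(t+C\log t)$.
- (c) If $d=2$, every hole has diameter at most $C\log t$, and $c\log t\le M(t)\le C(\log t)^2$.

The lower bounds in (a) and (c) are due to Damron, Gold, Lam and Shen [DGLS, Theorem 1.1]. The upper bounds are new.

**Corollary 4.** For every $d\ge 2$ and $k\ge2$ there are sites $y_1,\dots,y_k$ such that, with probability as close to $1$ as desired, each $y_i$ is the $T$-nearest of them to infinitely many sites. Thus any finite number of equally strong types can coexist in the Richardson model.

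### Previous results

Differentiability of the limit shape is a long-standing problem; see [ADH]. Auffinger and Damron [AD] proved it at the edge of the planar percolation cone. Bakhtin and Dow [BaD] proved it for certain models in continuous space.

In October 2026, OpenAI [OAI] announced differentiability on $\mathbb Z^2$ for Gamma weights, and strict convexity on $\mathbb Z^2$ for exponential weights. I rely on the accounts of that manuscript in [AB, JRS]. Janjigian, Rassoul-Agha and Seppäläinen [JRS] adapted the differentiability proof to planar last-passage percolation with general weights. To my knowledge, differentiability was not known for any i.i.d. law when $d\ge3$, and no modulus of continuity was known when $d=2$. We use none of these results.

Damron, Hanson and Lam [DHL] bounded the perimeter by $Ct^{d-1}$ for most times. Under the unproved uniform curvature assumption, they bounded it by $t^{d-1}(\log t)^C$ for all large times. For the Eden model, the sharp bound is called wide open in [MRS], even as a high-probability statement. For planar holes, [DGLS] proved $M(t)\le Ct\log t$ unconditionally, and $M(t)\le(\log t)^C$ under uniform curvature.

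We do not prove strict convexity, treat laws outside (A), or bound the volume of holes for $d\ge3$.

### Idea of the proof

Suppose $g$ has a corner, with extreme supporting functionals $\ell_\pm$, and put $h=(\ell_+-\ell_-)/2$. Measured against $\ell_+$, a path can increase $h$ by $W$ at cost $\varepsilon W$. It can therefore reach a fresh, independent slab almost for free. As in the planar proofs, we seek a contradiction by building paths that beat the time constant.

Let $L(a)$ and $V(a)$ be the radius and volume of the set of displacements achievable at expected cost $a$ inside the slab $|h|\le a$. There are two new estimates.

1. A path that *gains* $a/4$ exists with probability at least $\rho^{-C}$, where $\rho=V(2a)/V(a/128)$ (Lemma 13).
2. This probability may be tiny. But a path of length $L(Ka)$ has many places from which to visit a fresh slab and look for such a gain, so $L(Ka)$ cannot be large (Lemma 14).

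Together they give $L(Ka)\le L(2a)\rho^C$, with $C$ independent of $K$. Since $V\le L^{2d}$, this is impossible for large $K$.

## 2. Tools

Constants $c,C$ depend only on $d$ and the weight law, unless a subscript indicates otherwise. We write $|\cdot|$ for the Euclidean norm, $[\cdot]_+$ for the positive part, and $\mu=g(e_1)$. The passage time over paths with all vertices in $G$ is $T_G$; it is $\infty$ if there is no such path.

Given a linear functional $\ell$, the *excess* of a path $\gamma$ from $x$ to $y$ is $X(\gamma)=T(\gamma)-\ell(y-x)$. Put $X_G(x,y)=T_G(x,y)-\ell(y-x)$, and let $X_G(P,P')$ be its minimum over $x\in P$, $y\in P'$. If $\ell\le g$, then $\ell$ changes by at most $\mu$ along an edge.

By (A), $\varphi(z)\le C(1+z^2)$, so the weights have an exponential moment. We use four basic facts.

**(F1)** $\mathbb ET(0,x)\ge g(x)$, and almost surely $T(0,x)=g(x)+o(|x|)$ [CD, Ke].

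**(F2)** Let $\tau_*$ be the infimum of the support. For some $\delta_0>0$, the probability that some self-avoiding $n$-edge path from $0$ has weight at most $(\tau_*+2\delta_0)n$ is at most $e^{-n}$.

Indeed, at least half the edges of such a path have weight at most $\tau_*+4\delta_0$, and a union bound applies. It follows that $g(x)\ge(\tau_*+2\delta_0)|x|_1$, that geodesics exist in connected subgraphs, and that the geodesic from $0$ to a distant $x$ has at most $C|x|$ edges.

**(F3)** If $|x|\le r$ and $r^{3/5}\le t\le r$, then $\mathbb P(|T(0,x)-g(x)|\ge t)\le Ce^{-ct^2/r}$.

This combines Talagrand's concentration inequality [Ta] with Alexander's bound $\mathbb ET(0,x)\le g(x)+C|x|^{1/2}\log(2+|x|)$ [Al]; see [ADH, Chapter 3]. When $|x|\le ct$, use a Chernoff bound along a fixed path instead.

**(F4)** $\mathbb E[\tau_e-t\mid\tau_e>t]\le C$ whenever $t\ge0$ and $\mathbb P(\tau_e>t)>0$.

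This is clear if $\mathbb P(\tau_e>t)\ge\frac12$. Otherwise $t=\varphi(z)$ with $z>0$, and $\varphi(z+y)-\varphi(z)\le C(1+z)y+\kappa y^2/2$ for $y\geq 0$. Given $Z>z$, the overshoot $Z-z$ has mean at most $C/(1+z)$ and bounded second moment.

### Counting

A *path event* says that some path $\gamma$ in a given deterministic family satisfies $T(\gamma)\le t_\gamma$, for given numbers $t_\gamma$. Such a path is a *witness*.

**Lemma 5.** Consider countably many labels, each with at most $Q$ successors, and fix a label $q_0$. To each label $q$ and successor $q'$ attach a path event $E(q,q')$. Let $\theta\in(0,1)$, and suppose $\sup\mathbb P(E(q,q'))<(2Q)^{-1/\theta}$. Then almost surely, for all large $m$, there is no chain of successors $q_0,\dots,q_m$ for which at least $\theta m$ of the events $E(q_{i-1},q_i)$ have edge-disjoint witnesses.

*Proof.* Call the supremum $p$. By the BK inequality [BK, Ke], such a chain exists with probability at most $(2Qp^\theta)^m$, which is summable. ∎

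### Extending a path from a random endpoint

**Lemma 6.** Let $P,P'\subset G$ be finite and nonempty, and let $o\in G$. Suppose $\mathbb E[X_G(y,o)]_+\le b$ for all $y\in P'$. Then for every $t$,
$$\mathbb P\big(X_G(P,o)\le t+2b+C\big)\ge\tfrac12\,\mathbb P\big(X_G(P,P')\le t\big).$$
The same holds with all paths reversed.

*Proof.* Put $U(w)=\min_{x\in P}(\ell(x)+T_G(x,w))$. On the event $\{X_G(P,P')\le t\}$, let $y$ minimize $U$ among the points of $P'$ with $U(y)\le\ell(y)+t$. Let $\mathcal A=\{w:U(w)\le U(y)\}$, which is finite.

Condition on this event, on $\mathcal A$, and on the weights inside $\mathcal A$. These data determine $y$ and $U|_{\mathcal A}$. The only constraint on the remaining weights is that $\tau_{ww'}>U(y)-U(w)$ for edges with $w\in\mathcal A$ and $w'\in G\setminus\mathcal A$.

Resample all edges touching $\mathcal A$, obtaining passage times $T'$. The new environment is conditionally i.i.d. and independent of the original boundary weights. If $o\notin\mathcal A$, let $ww'$ be the last edge by which the $T'_G$-geodesic from $y$ to $o$ leaves $\mathcal A$. The weights after that edge are unchanged, so
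$$U(o)\le U(y)+T'_G(y,o)+R,\qquad R=\tau_{ww'}-(U(y)-U(w))\ge0.$$
If $o\in\mathcal A$, this holds with $R=0$. Hence $X_G(P,o)\le t+[X'_G(y,o)]_++R$. By (F4), the last two terms together have conditional mean at most $b+C$. Apply Markov's inequality.

For the reversed statement, replace $\ell$ by $-\ell$. ∎

### Amplifying a lower deviation

The next lemma plays the role that Ehrhard's inequality [Eh] plays for concave functions of Gaussians.

**Lemma 7.** Let $F=T_G(x,y)-t_0$, where $t_0\in\mathbb R$. Let $b>0$ and $H,\Theta\ge1$. If $\mathbb E[F]_+\ge b$ and $\mathbb P(F\le b/4)\ge e^{-H}$, then
$$\mathbb P(F\le-\Theta b+C_\Theta H)\ge e^{-C_\Theta H}.$$

*Proof.* Replacing $G$ by a large finite subset and $H$ by $2H$, we may assume $G$ is finite. Then $F$ is a function of a standard Gaussian vector, and $F(z)-\kappa|z|^2/2$ is concave, being a minimum of concave functions.

*Step 1: two separated sets.* Let $\tilde F=F+\kappa\mathcal E$, where $\mathcal E$ is an independent exponential variable of mean one. Up to a constant factor,
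$$\mathbb P(\tilde F\ge t)=\int\exp\Big(\min\Big\{\frac{F(z)-t}{\kappa},0\Big\}-\frac{|z|^2}2\Big)\,dz .$$
The exponent is jointly concave in $(z,t)$. By Prékopa's theorem [Pr], this tail is log-concave in $t$.

Let $q_1<q_3$ be the lower and upper quartiles of $\tilde F$. Log-concavity gives $\mathbb P(\tilde F\ge q_3+v(q_3-q_1))\le3^{-v}/4$ for $v\ge0$. Therefore $b\le[q_3]_++(q_3-q_1)/4$, so either $q_3\ge b/2$ or $q_3-q_1\ge2b$. In both cases $t=\min(q_1,b/4)$ satisfies $q_3\ge t+b/4$. Since $\frac14-e^{-3}>e^{-2}$, both sets
$$A_0=\{F\ge t+b/4-3\kappa\},\qquad A_1=\{F\le t\}$$
have probability at least $e^{-2H}$.

*Step 2: extrapolation.* Let $W$ be a standard Brownian motion. The Boué–Dupuis formula [BD] says that, for bounded measurable $f$,
$$-\log\mathbb Ee^{-f(W_1)}=\inf_u\mathbb E\Big[f\Big(W_1+\int_0^1u\Big)+\frac12\int_0^1|u|^2\Big],$$
where $u$ ranges over progressively measurable processes.

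Taking $f=30H\mathbf 1_{A_i^c}$ gives drifts $u_0,u_1$ with $\mathbb E\int|u_i|^2\le6H$, such that $z_i=W_1+\int u_i$ lies in $A_i$ with probability at least $9/10$. With probability at least $1/2$ we then have $z_0\in A_0$, $z_1\in A_1$ and $|z_1-z_0|^2\le80H$.

Put $\theta=4\Theta+1$. On this event, semiconcavity gives
$$F(z_1+\theta(z_1-z_0))\le F(z_1)+\theta(F(z_1)-F(z_0))+\tfrac\kappa2\theta(\theta+1)|z_1-z_0|^2\le-\Theta b+C_\Theta H.$$
Let $A=\{F\le-\Theta b+C_\Theta H\}$. The drift $u=u_1+\theta(u_1-u_0)$ reaches $A$ with probability at least $1/2$, and
$$\tfrac12\mathbb E\int|u|^2\le H':=3(1+2\theta)^2H.$$
The formula with $f=4H'\mathbf 1_{A^c}$ yields $\mathbb P(A)+e^{-4H'}\ge e^{-3H'}$. So $\mathbb P(A)\ge e^{-4H'}$. ∎

### Clean crossings

Let $\gamma$ run from $0$ to a point where $\ell=\Lambda$, and let $0<t<\Lambda$. Let $\xi$ be the first vertex of $\gamma$ with $\ell>t$. Let $\zeta$ be the last vertex with $\ell\le t$, and $\zeta^+$ the vertex after it. The level $t$ is *$R$-clean* if the part of $\gamma$ from $\xi$ to $\zeta^+$ has diameter at most $R$.

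**Lemma 8.** For each $\theta>0$ there are $\delta,R,\Lambda_0>0$ with the following property. Let $\ell\le g$ be linear and let $\Lambda\ge\Lambda_0$. With probability at least $3/4$, for every self-avoiding path from $0$ to $\{\ell=\Lambda\}$ of weight at most $(1+\delta)\Lambda$, the levels that are not $R$-clean have Lebesgue measure at most $\theta\Lambda$.

*Proof.* Take $\delta=\min(\theta,1)/48$, a large $R_0\ge\mu/\delta$, and $R_1=R_0+\mu$. Let $x_0=0$, and let $x_{i+1}$ be the first vertex after $x_i$ with $g(x_{i+1}-x_i)\ge R_0$. This gives $m$ complete segments and a final segment ending at the endpoint $x_{m+1}$. Note that $m+1\ge\Lambda/R_1$.

Apply (F3) and Lemma 5. If $R_0$ and then $\Lambda_0$ are large, with probability at least $3/4$ every such path has at most $\delta m$ complete segments of weight at most $(1-\delta)R_0$. Then $(1-\delta)^2mR_0\le(1+\delta)\Lambda$, so $(m+1)R_1\le(1+6\delta)\Lambda$. The nonnegative numbers $d_i=R_1-\ell(x_{i+1}-x_i)$ therefore sum to at most $6\delta\Lambda$.

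Suppose $\xi$ lies in segment $i$ and $\zeta^+$ in segment $i'\ge i$. Both $\ell(x_i)$ and $\ell(x_{i'})$ are within $2R_1$ of $t$. If $i'-i<8$, the level is $CR_1$-clean. Otherwise,
$$d_i+\dots+d_{i'-1}\ge(i'-i-4)R_1\ge(i'-i)R_1/2 .$$
Choosing disjoint intervals of this kind greedily from the left shows that at most $12\delta\Lambda/R_1$ indices $i$ begin one. Each such index accounts for levels of measure at most $4R_1$. The total is at most $48\delta\Lambda\le\theta\Lambda$. ∎

## 3. There are no approximate corners

**Proposition 9.** There are $\varepsilon\in(0,\frac1{100})$, $\beta\ge1$ and $s_0>0$ such that the following is impossible for $0<s\le s_0$. There exist linear functionals $\ell_\pm\le g$ and vectors $u,w_\pm$ with norms in $[1,2]$ such that, with $h=(\ell_+-\ell_-)/2$, both signs $\sigma$ satisfy
$$g(u)-\ell_\sigma(u)\le s^\beta,\tag{H1}$$
$$\sigma h(w_\sigma)\ge s,\qquad g(w_\sigma)-\ell_\sigma(w_\sigma)\le\varepsilon\,\sigma h(w_\sigma).\tag{H2}$$

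Assume that such data exist. We will choose a large $K$, then a small $\varepsilon$, then a large $\beta$, and finally a small $s_0$. The constants $c,C,C_1,C_2$ depend on none of these choices.

Put $\ell_0=(\ell_++\ell_-)/2$. Write $X^+,X^-,X^0$ for the excesses with respect to $\ell_+,\ell_-,\ell_0$. For a path with displacement $y$, we have $X^\pm=X^0\mp h(y)$. We call $h$ the *height*. Define
$$S_a=\{x\in\mathbb Z^d:|h(x)|\le a\},\qquad\Gamma(a)=\{x:\mathbb E[X^0_{S_a}(0,x)]_+\le a\},$$
$$L(a)=\sup_{x\in\Gamma(a)}|x|,\qquad V(a)=\#\Gamma(a).$$
The sets $\Gamma(a)\subset S_a$ increase with $a$, and concatenating paths gives
$$\Gamma(a)+\Gamma(a')\subset\Gamma(a+a').\tag{1}$$
All neighbours of $0$ lie in $\Gamma(C)$. Hence $L(a)\ge ca$ for $a\ge C$.

A *shortcut of size $a$* is a pair $(\sigma,y)\in\{+,-\}\times\mathbb Z^d$. Its *length* is $|y|$, and its *probability* is
$$p=\mathbb P\big(X^\sigma_{S_a}(0,y)\le-a/4\big).$$

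**Lemma 10.** Let $a\ge C$.

- (a) There is a shortcut of size $a$, length at most $Ca$, and probability at least $e^{-Ca}$.
- (b) Suppose $\mathbb P(X^\sigma_{S_a}(0,y)\le-a+H)\ge e^{-H}$ for some $\sigma\in\{+,-,0\}$. Then there is a shortcut of size $a$, length at most $|y|+Ca$, and probability at least $e^{-CH}$.

*Proof.* (a) Let $y=\lfloor C'au\rfloor$ with $C'$ a large constant. Take a path with $|y|_1$ edges that follows the segment $[0,y]$ within bounded distance. It lies in $S_a$, because $|h(u)|\le s^\beta$. With probability at least $e^{-Ca}$, all its weights are at most $\tau_*+\delta_0$. By (F2) and (H1), its excess is then at most $-\delta_0|y|_1+C'as^\beta+C\le-a$.

(b) If $H>a/2$, use (a). Otherwise use $y$ itself. When $\sigma=0$, note that $X^+\le X^0$ or $X^-\le X^0$, according to the sign of $h(y)$. ∎

### 3.1 A scale with both shortcuts and cheap jumps

**Lemma 11.** There is $a_0\in[\log(1/s),s^{-3}]$ with the following properties.

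- (a) There is a shortcut of size $a_0$, length at most $s^{-5}$, and probability at least $s^{C_\varepsilon}$.
- (b) For each sign $\sigma$ and each $W\ge a_0$, there is $z\in\mathbb Z^d$ with $W\le\sigma h(z)\le2W$ and $\mathbb E[X^\sigma_J(0,z)]_+\le C\varepsilon W$, where
$$J=\{x:\ 0\le\ell_\sigma(x)\le\ell_\sigma(z),\ \ -2a_0\le\sigma h(x)\le\sigma h(z)+2a_0\}.$$

We call the geodesic from $x$ to $x+z$ in $x+J$ the *jump* from $x$.

*Proof.* Let $r=s^{-4}$, and let $C_1\ge13d$ be a large constant. Call $a$ *quiet* if
$$\mathbb P(X^\sigma_{S_a}(0,y)\le-\varepsilon a)\le r^{-C_1}\quad\text{for both signs }\sigma\text{ and all }|y|\le3r .$$
By (F3), every $a\in[r^{2/3},2r^{2/3}]$ is quiet. Let $a_0$ be the first quiet term of the sequence $2^jC_1\varepsilon^{-1}\log r$, $j\ge0$. Then $a_0\le2r^{2/3}\le s^{-3}$.

(a) If $a_0$ is the first term, use Lemma 10(a). Otherwise $a_0/2$ is not quiet; let $(\sigma,y)$ show this. Apply Lemma 7 with
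$$b=\varepsilon a_0/2,\quad F=X^\sigma_{S_{a_0}}(0,y)+b,\quad H=C_1\log r,\quad\Theta=2/\varepsilon.$$
Here $\mathbb EF\ge b$ by (F1). Then apply Lemma 10(b).

(b) By symmetry take $\sigma=+$, and write $a=a_0$.

*Step 1: a jump of polynomially small probability.* Consider the geodesic from $0$ to $\lfloor Nw_+\rfloor$ as $N\to\infty$. Cut it into pieces, ending a piece as soon as one of the following occurs:

1. its displacement $z$ has $|h(z)|>a/4$;
2. its displacement has $|z|>r$;
3. it contains a subpath with $\min(X^+,X^-)\le-\varepsilon a$.

Let $m$ be the number of complete pieces. The total height gained is at most $ma/2$. By (H2) and (F1), for large $N$ we have $m\ge sN/a$, and the total $X^+$-excess is at most $\varepsilon am$. We discard three groups of pieces.

- At most $CN/r\le m/10$ pieces satisfy 2.
- At most $m/10$ pieces satisfy 3. Indeed, by quietness, a given vertex starts such a piece with probability at most $Cr^{2d-C_1}$. Apply Lemma 5 with $Q=Cr^d$.
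- At most $m/10$ pieces have $X^+>40\varepsilon a$. This is because every piece, including the incomplete one, has $X^+\ge-\varepsilon a-\mu\ge-2\varepsilon a$.

Each remaining piece has $a/4<h(z)\le a/4+\mu$. For if $h(z)<-a/4$, then $X^-=X^++2h(z)\le-\varepsilon a$, and 3 would hold.

All subpaths of a remaining piece have $X^+>-\varepsilon a$. So its initial and final segments have $X^+\le41\varepsilon a$. Relative to its starting point, the piece therefore lies in
$$J'=\{x\in S_a:-41\varepsilon a\le\ell_+(x)\le\ell_+(z)+41\varepsilon a\}.$$
Lemma 5 with $\theta=1/2$ now gives a deterministic $z$, with $|z|\le r$ and $a/4<h(z)\le a/4+\mu$, such that
$$\mathbb P(X^+_{J'}(0,z)\le40\varepsilon a)\ge r^{-3d}.$$

*Step 2: its mean is small.* Suppose $\mathbb E[X^+_{J'}(0,z)]_+\ge160\varepsilon a$. Lemma 7 gives
$$\mathbb P(X^+_{J'}(0,z)\le-160\varepsilon a+C'\log r)\ge r^{-C'},$$
with $C'$ independent of $C_1$. Choose $C_1>C'$. Since $\varepsilon a\ge C_1\log r$, this contradicts quietness. Hence $\mathbb E[X^+_{J'}(0,z)]_+<160\varepsilon a$.

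*Step 3: padding.* Choose a neighbour $e$ of $0$ with $\ell_+(e)\ge c$. Add $k=\lceil41\varepsilon a/c\rceil$ steps in direction $e$ at each end of the path. The new displacement $z'=z+2ke$ has $a/5\le h(z')\le a$. The new path lies in $S_{2a}\cap\{0\le\ell_+\le\ell_+(z')\}$, and its expected positive excess is at most $C\varepsilon a$. Concatenating $\lceil W/h(z')\rceil$ translates proves (b). ∎

### 3.2 Gains inside a slab are unlikely

**Lemma 12.** For $W\ge a_0$, $b>0$, $y\in\mathbb Z^d$ and either sign $\sigma$,
$$\mathbb P(X^\sigma_{S_W}(0,y)\le-b)\le C\varepsilon W/b.$$

*Proof.* Take $\sigma=+$, call the probability $p$, and assume $y\in S_W$. Choose a jump with $7W\le h(z)\le14W$.

Build a path in stages, starting from $Y_0=0$. If $X^+_{Y_j+S_W}(Y_j,Y_j+y)\le-b$, follow the corresponding path to $Y_j+y$ and then jump. Otherwise jump from $Y_j$. Call the endpoint $Y_{j+1}$.

Each stage gains height at least $6W$. So the event $\{Y_j=x\}$ depends only on edges of height at most $h(x)-5W$, while a stage started at $x$ uses only edges of height at least $h(x)-3W$. Bound the excess of the jump taken by the sum of the positive excesses of the two possible jumps. This gives
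$$\mathbb E[T(0,Y_n)-\ell_+(Y_n)]\le n(-pb+C\varepsilon W).$$
Since $|Y_n|\le n(|y|+|z|)$ and $\ell_+\le g$, the left side is at least $-o(n)$ by (F3). ∎

### 3.3 Shortcuts from volume growth

Cutting a geodesic at its exits from a set of small expected excess is an idea of Alexander [Al]. We combine it with Ruzsa's covering argument, so that the count involves only a ratio of volumes.

**Lemma 13.** Let $a\ge a_0$, and suppose $L(2a)\le s^{-\beta}$. Put $\rho=V(2a)/V(a/128)$. Then $\rho\ge2$, and there is a shortcut of size $a$, length at most $CL(2a)$, and probability at least $\rho^{-C}$.

*Proof.* Put $b=a/128$. The set $\Gamma(b)+\Gamma(b)+\Gamma(b)$ has at least $3V(b)-2\ge2V(b)$ elements, so $\rho\ge2$ by (1).

*Step 1: a net.* By pigeonholing the sums of two elements of $\Gamma(b)$, choose $z\in\Gamma(2b)$ such that
$$\Sigma=\Gamma(b)\cap(z-\Gamma(b))\quad\text{has}\quad\#\Sigma\ge V(b)^2/V(2b).$$
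Put $\Delta=\Sigma-\Sigma$. Since $\Sigma=z-\Sigma$,
$$\Delta=-\Delta,\qquad\Delta+z=\Sigma+\Sigma\subset\Gamma(2b).\tag{2}$$
Take a maximal set of *labels* $q\in\mathbb Z^d$ for which the sets $q+\Sigma$ are disjoint. By maximality, every vertex $x$ has a label $\pi(x)$ with $x\in\pi(x)+\Delta$.

Put $y(q,q')=q'-q+2z$. Call $q'$ a successor of $q$ if $y(q,q')\in\Gamma(a+5b)-2z$. In that case $|y(q,q')|\le3L(2a)$ and $q'+\Sigma\subset q-4z+\Gamma(2a)$. So each label has at most $V(2a)/\#\Sigma\le\rho^2$ successors.

*Step 2: cutting a geodesic.* Cut the geodesic from $0$ to $\lfloor Nu\rfloor$ into pieces. A piece starting at $x$ ends at the first vertex $x'$ where one of the following holds:

1. $y(\pi(x),\pi(x'))\notin\Gamma(a)$;
2. $|h(x'-x)|>a/2$;
3. the piece has $X^0<-a/2$.

None of these holds at $x'=x$, since $2z\in\Gamma(4b)$. By (2), one step changes the label by an element of $\Gamma(5b)-2z$. Hence $\pi(x')$ is a successor of $\pi(x)$, and $|x'-x|\le CL(2a)$.

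If there are $m$ complete pieces, then $N\le C(m+1)L(2a)$. By (H1) and (F1), for large $N$ the total $X^0$-excess is at most $2s^\beta N\le C(m+1)$. Every piece has $X^0\ge-a$. So at least $m/512$ complete pieces have $X^0\le b$. Otherwise the total excess would be at least $mb/2-a$, which is too large because $b\ge\log(1/s)/128$.

Consider one of these pieces, with labels $q,q'$. It lies in $G'=q-z+S_{3a/4}$, and it joins $P=q+\Delta$ to $P'=(q'+\Delta)\cap G'$. If 2 or 3 holds, it witnesses one of the two events
$$E^\pm=\{X^\pm_{G'}(P,P')\le b-a/2\}.$$
If 1 holds, it witnesses
$$E^0=\{X^0_{G'}(P,P')\le b\},$$
an event that we allow only when $y(q,q')\notin\Gamma(a)$. By Lemma 5, for some label $q$ and successor $q'$, one of the allowed events $E^\sigma$ has probability at least $\rho^{-C}$.

*Step 3: fixing the endpoints.* Let $G=q-z+S_a$. For $x\in P$ and $x'\in P'$, both $x-(q-z)$ and $(q'+z)-x'$ lie in $\Gamma(2b)$, by (2). Therefore
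$$\mathbb E[X^\sigma_G(q-z,x)]_+\le4b,\qquad\mathbb E[X^\sigma_G(x',q'+z)]_+\le4b.$$
Apply Lemma 6 at both ends. This adds at most $20b$ to the excess and divides the probability by at most $4$. Translate $q-z$ to $0$, and write $y=y(q,q')$.

If $\sigma=\pm$, then $(\sigma,y)$ is the required shortcut, because $21b-a/2\le-a/4$.

If $\sigma=0$, then $\mathbb P(X^0_{S_a}(0,y)\le a/4)\ge\rho^{-C}$. Also $\mathbb E[X^0_{S_a}(0,y)]_+>a$, because $y\notin\Gamma(a)$. Lemma 7 with $\Theta=1$, followed by Lemma 10(b), gives the required shortcut. ∎

### 3.4 Long paths find rare shortcuts

**Lemma 14.** Fix an integer $K\ge1$. Let $\varepsilon$ be small enough depending on $K$, and then let $s$ be small enough. If $a\ge a_0$ and $(\sigma,y)$ is a shortcut of size $a$ and probability $p>0$, then
$$L(Ka)\le(|y|+a)\,p^{-2}.$$

*Proof.* Take $\sigma=+$, and write $\ell=\ell_+$, $X=X^+$, $A=Ka$ and $n=40K$. By Lemma 12, $p\le C\varepsilon$.

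Suppose that some $x\in\Gamma(A)$ has $|x|>(|y|+a)p^{-2}$. We will insert $n$ shortcuts into a path from $0$ to $x$, and contradict Lemma 12.

We have $g(x)-\ell(x)\le\mathbb E[X_{S_A}(0,x)]_+\le2A$ and $A\le CK\varepsilon^2|x|$. So $\Lambda:=\ell(x)\ge c|x|$.

Let $r=\lceil C(|y|+\log(2/p))\rceil$. Let $\mathcal G$ be the event that some path from $0$ to $y$ in $S_a$, with at most $r$ edges, has excess at most $-a/4$. By (F2), $p':=\mathbb P(\mathcal G)\ge p/2$. Put
$$N=\Big\lfloor\frac{\Lambda}{4\mu r(2n+1)}\Big\rfloor .$$
Since $\Lambda/r\ge cp^{-2}/\log(2/p)$ and $p\le C\varepsilon$, we have $Np'\ge1$ when $\varepsilon$ is small.

*Step 1: levels.* For $\nu\in[0,1)$ and $m\in\{0,\dots,N-1\}^n$, set
$$t_j=\frac{(2j-1)\Lambda}{2n+1}+4\mu r(m_j+\nu)\quad(1\le j\le n),\qquad t_0=-\infty,\quad t_{n+1}=\infty.$$
Take $\delta,R$ from Lemma 8 with $\theta=1/(12n^2)$. We may assume $8A\le\delta\Lambda$. Since $A\ge\log(1/s)$, we may also assume that $A$ is much larger than $nR$ and $\Lambda_0$.

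Call an environment on $S_A$ *good for $m$* if its geodesic from $0$ to $x$ has excess at most $8A$ and the levels $t_1,\dots,t_n$ are all $R$-clean for it.

By Markov's inequality and Lemma 8, with probability at least $1/2$ the excess is at most $8A$ and the unclean levels have measure at most $\theta\Lambda$. If $(m,\nu)$ is chosen uniformly, each $t_j$ is uniform on an interval of length at least $\Lambda/(6n)$. So we can fix $\nu$ such that
$$\sum_m\mathbb P(\text{an i.i.d. environment is good for }m)\ge N^n/4.\tag{3}$$

*Step 2: gluing.* Choose a jump with $10A\le h(z)\le20A$, and put $w=y+2z$. The slabs $S^j=jw+S_A$, $0\le j\le n$, are disjoint. For each $m$, define an environment on the edges $e$ of $S_A$ by
$$\tau^m_e=\tau_{e+jw}\qquad\text{when}\quad t_j<\min_{v\in e}\ell(v)\le t_{j+1}.$$
Call these edges $e+jw$ *used*. For fixed $m$ they form a deterministic set, and $\tau^m$ is i.i.d.

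Suppose $\tau^m$ is good for $m$, with geodesic $\gamma$. Let $\xi_j,\zeta_j,\zeta_j^+$ be the vertices attached to the level $t_j$ as in Lemma 8. Put $\zeta_0^+=0$ and $\xi_{n+1}=x$. The levels are clean and far apart, so $\zeta_j^+$ precedes $\xi_{j+1}$. The part of $\gamma$ between these two vertices, translated by $jw$, has the same weight in $\tau$ as it had in $\tau^m$.

Join these $n+1$ translated parts by $n$ connectors. The $j$-th connector runs from $\xi_j+(j-1)w$ to $\zeta_j^++jw$, and consists of:

1. a jump;
2. a translate of the best path from $0$ to $y$ in $S_a$ with at most $r$ edges;
3. a fixed shortest lattice path with displacement $\zeta_j-\xi_j$;
4. a jump, which ends at $\zeta_j+jw$;
5. the edge from $\zeta_j+jw$ to $\zeta_j^++jw$.

We check that no connector involves a used edge. Measure heights from $(j-1)w$. Then $S^{j-1}$ occupies $[-A,A]$, and $S^j$ lies at heights at least $h(z)+8A$.

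- Parts 2 and 3 have heights within $3A$ of $h(z)$, so they lie strictly between these slabs.
- Part 1 has heights in $[-3A,h(z)+3A]$, so it can meet only the slab $S^{j-1}$. Its vertices $v$ satisfy $\ell(v-(j-1)w)\ge\ell(\xi_j)>t_j$, so its edges are unused.
- In the same way, parts 4 and 5 can meet only $S^j$. Each of their edges has an endpoint $v$ with $\ell(v-jw)\le\ell(\zeta_j)\le t_j$, so it is unused.

*Step 3: first moment.* Let $E_m$ be the event that the following three conditions hold:

- $\tau^m$ is good for $m$.
- For every $j$, the translate of $\mathcal G$ by $\xi_j+(j-1)w+z$ occurs.
- $Y\le A$, where $Y$ is the sum of the positive excesses of all $2n$ jumps and the weights of all parts 3 and 5.

Condition on a good $\tau^m$. The unused edges are still i.i.d. The $n$ translates of $\mathcal G$ lie in different gaps between slabs, so they all occur with probability $(p')^n$. The conditional mean of $Y$ is at most $Cn(\varepsilon A+R)\le A/2$, so $Y\le A$ with probability at least $1/2$.

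Both events are decreasing. By the Harris–FKG inequality and (3), $Z=\sum_m\mathbf 1_{E_m}$ satisfies
$$\mathbb EZ\ge(Np')^n/8 .$$

*Step 4: second moment.* Now condition instead on all weights in $S^0,\dots,S^n$. This determines every $\tau^m$, and hence the locations of all the translates of $\mathcal G$. Those translates depend only on edges outside the slabs.

If $m_j\ne m_j'$, the $j$-th translates for $m$ and $m'$ start at $\ell$-distance at least $4\mu r-\mu>2\mu r$ from each other. So they depend on disjoint sets of edges. Thus
$$\mathbb P(E_m\cap E_{m'})\le(p')^{\,n+\#\{j:\,m_j\ne m_j'\}},$$
and
$$\mathbb EZ^2\le(Np')^n(1+Np')^n\le2^n(Np')^{2n}.$$
It follows that $\mathbb P(Z>0)\ge2^{-n}/64$.

*Step 5: contradiction.* On $E_m$, the path we built runs from $0$ to the deterministic point $x+nw$ inside $S_{50nA}$. Its excess is at most $8A-na/4+A=-A$. Lemma 12 therefore gives $2^{-n}/64\le Cn\varepsilon$. This is false for small $\varepsilon$. ∎

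### 3.5 Proof of Proposition 9

Lemmas 13 and 14 give a constant $C_2$, **independent of $K$**, such that
$$L(Ka)\le L(2a)\Big(\frac{V(2a)}{V(a/128)}\Big)^{C_2}\quad\text{whenever }a\ge a_0\text{ and }L(2a)\le s^{-\beta}.\tag{4}$$
Choose $K=2^k$ with $k-1\ge32dC_2$. Then choose $\varepsilon$ as Lemmas 11 and 14 require.

For $j\ge-7$, put $l_j=\log L(2^ja_0)$ and $v_j=\log V(2^ja_0)$. These sequences are nondecreasing, and $0\le v_j\le2d\,l_j$. Lemmas 11(a) and 14 give $l_k\le C_\varepsilon\log(1/s)$. Choose $\beta\ge2C_\varepsilon$.

We claim that $l_j\le2l_k$ for all $j$. This holds for $j\le k$. Suppose $l_{J+1}\le2l_k$, where $J\ge0$. Then (4) gives
$$l_{j+k}-l_{j+1}\le C_2(v_{j+1}-v_{j-7})\qquad(0\le j\le J).$$
Summing over $j$, we obtain
$$(k-1)(l_{J+2}-l_k)\le\sum_{i=1}^{k-1}(l_{J+1+i}-l_i)\le8C_2v_{J+1}\le16dC_2\,l_{J+1}.$$
Hence $l_{J+2}\le l_k+l_{J+1}/2\le2l_k$, which proves the claim.

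So $L$ is bounded. This contradicts $L(a)\ge ca$. ∎

## 4. Proof of Theorem 1

Fix orthonormal vectors $u,v$. For $|t|\le1$, choose a linear functional $\ell^t\le g$ that equals $g$ at $u+tv$. By convexity, $\ell^t(v)$ is nondecreasing in $t$. So $D(t)=\ell^t(v)-\ell^{-t}(v)$ is nonnegative, nondecreasing and bounded on $(0,1]$.

Put $t'=t^{3\beta+1}$. We claim that for all small $t$, uniformly in $u,v$,
$$D(t')\le\max\{(1-\varepsilon/3)D(t),\,t\}.\tag{5}$$
Suppose not. Take $\ell_\pm=\ell^{\pm t'}$, $w_\pm=u\pm tv$ and $s=t^3$. Then $g(u)-\ell_\pm(u)\le Ct'\le s^\beta$, which is (H1). Next,
$$\sigma h(w_\sigma)\ge tD(t')/2-Ct'\ge tD(t)/3\ge s.$$
Finally,
$$g(w_+)-\ell_+(w_+)=(\ell^t-\ell^{t'})(u+t'v)+(t-t')(\ell^t-\ell^{t'})(v)\le t\big(D(t)-D(t')\big)\le\varepsilon tD(t)/3,$$
and the same bound holds for $w_-$. So (H2) holds too, contradicting Proposition 9.

Iterating (5) gives $D(t)\le C\omega(t)$ for some $\alpha>0$. Any supporting functional $\ell$ at $u$ satisfies $0\le g(u+tv)-\ell(u+tv)\le tD(t)$. By homogeneity, $g$ is differentiable at every $x\ne0$, and
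$$0\le g(x+y)-g(x)-\nabla g(x)\cdot y\le C|y|\,\omega(|y|/|x|).\tag{6}$$

Let $x'\neq0$, let $r=|x'-x|$, and let $e$ be a unit vector. Since $\nabla g(x)\cdot x'\le g(x')=\nabla g(x')\cdot x'$,
$$r(\nabla g(x')-\nabla g(x))\cdot e\le g(x'+re)-\nabla g(x)\cdot(x'+re)\le Cr\,\omega(r/|x|),$$
where the last step is (6). This is the stated modulus. ∎

## 5. Proofs of Theorem 2 and Corollary 4

Let $\lambda(x)$ be the least integer $\lambda\ge1$ such that
$$|T(z,z')-g(z'-z)|\le\lambda^{1/3}r^{2/3}\quad\text{whenever }r\ge\lambda\text{ and }|z-x|,|z'-x|\le r.\tag{7}$$
By (F3) and a union bound over dyadic ranges of $r$,
$$\mathbb P(\lambda(x)>n)\le\sum_{i\ge0}C(2^in)^{2d}e^{-c2^{i/3}n}\le Ce^{-cn}.$$

The rest of the proof is deterministic. Take $o=0$, and write $f=T(0,\cdot)$ and $\lambda=\lambda(x)$. Define
$$k_0=|x|/\lambda,\qquad k_{j+1}=k_j^{9/10},\qquad r_j=\lambda k_j,\qquad\varrho_j=\lambda k_j^{3/4}.$$
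We use only indices $j$ for which $k_j$ exceeds a large constant.

Let $|w-x|\le r_j/8$. If $j=0$, put $z=0$. If $j\ge1$, let $z$ be the first vertex of the geodesic from $w$ to $0$ with $|w-z|\ge r_j$. Define $p_j(w)=\nabla g(w-z)$.

We have $f(w)=f(z)+T(z,w)$ and $f(w')\le f(z)+T(z,w')$. So for $|w'-x|\le r_j/8$, (6) and (7) give
$$f(w')-f(w)\le p_j(w)\cdot(w'-w)+C|w'-w|\,\omega(|w'-w|/r_j)+C\lambda k_j^{2/3}.\tag{8}$$

Put $\delta_j=\max\{|p_j(w)-\nabla g(x)|:|w-x|\le2\varrho_j\}$. Theorem 1 gives $\delta_0\le C(\log k_0)^{-\alpha}$.

Let $|w-x|\le2\varrho_{j+1}$ and $|w'-w|\le\varrho_j$. Both points lie within $2\varrho_j\le r_{j+1}/8$ of $x$. Add (8) for $(w,w')$ at index $j+1$ to (8) for $(w',w)$ at index $j$. The result is
$$(\nabla g(x)-p_{j+1}(w))\cdot(w'-w)\le\varrho_j\big(\delta_j+C(\log k_j)^{-\alpha}\big).$$
Maximizing over $w'$ gives $\delta_{j+1}\le\delta_j+C(\log k_j)^{-\alpha}$. These errors form a geometric series, so
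$$\delta_j\le C(\log k_j)^{-\alpha}.$$

Now let $C_\delta\lambda\le|y|\le|x|/C_\delta$. If $|y|\le\varrho_0$, choose $j$ with $\varrho_{j+1}<|y|\le\varrho_j$. Then $k_j\ge C_\delta$. Apply (8) to $(x,x+y)$ and to $(x+y,x)$. Since $\varrho_{j+1}=\lambda k_j^{27/40}$ and $27/40>2/3$,
$$|f(x+y)-f(x)-\nabla g(x)\cdot y|\le C|y|(\log k_j)^{-\alpha}.$$
If $|y|>\varrho_0$, use (8) with $j=0$ together with Theorem 1. The error is then at most $C|y|(\omega(|y|/|x|)+k_0^{-1/12})$. In both cases the error is at most $\delta|y|$ when $C_\delta$ is large. ∎

*Proof of Corollary 4.* Every supporting functional of the limit shape is a gradient of $g$. So we can choose $x_1,\dots,x_k$ with $g(x_i)=1$ and distinct gradients $p_i$. By differentiability, $p_i\cdot x_j<1=p_i\cdot x_i$ for $j\ne i$.

Put $y_j=\lfloor Rx_j\rfloor$ and fix a small $\delta$. As $R\to\infty$, the event $C_\delta\lambda(0)\le\min_j|y_j|$ has probability tending to $1$. On this event, apply Theorem 2 with $x=0$ and $o=\lfloor nx_i\rfloor$. For all large $n$,
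$$T(o,y_j)=T(o,0)-R\,p_i\cdot x_j+O(\delta R+1).$$
This is smallest for $j=i$. ∎

## 6. Proof of Theorem 3

Write $f=T(0,\cdot)$. Note that $\nabla g(x)\cdot x=g(x)$, so $|\nabla g|\ge c$.

### Part (a)

Each hole contributes its own boundary edge, so $N(t)\le\#\partial_eB(t)$. It remains to bound the size of the set $\partial$ of vertices of $B(t)$ with a neighbour outside $B(t)$. For $x\in\partial$, we have $g(x)=(1+o(1))t$ by (F1), and $|f(x)-t|\le C\lambda(x)$ by (7).

*Step 1: the boundary lies near a small connected set.* Divide $\partial$ into boundedly many classes. Each class lies in a cube of side $ct$, with $c$ small, and has a common index $i$ maximizing $|\partial_ig(x)|$.

Consider a class with $i=d$, and write $x=(\bar x,x_d)$. Theorem 2, with a small fixed $\delta$, shows that any two points of the class satisfy
$$|x_d-x_d'|\le C'\big(|\bar x-\bar x'|+\lambda(x)+\lambda(x')\big).$$
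Define $\Psi(w)=\min_{x'}(x_d'+C'\lambda(x')+C'|w-\bar x'|)$, with the minimum over the class. Then $\Psi$ is $C'$-Lipschitz, and $|\Psi(\bar x)-x_d|\le C'\lambda(x)$ on the class.

Discretize these graphs and join them to the origin. We obtain a connected set $\mathcal S\ni0$ with $n=\lceil Ct^{d-1}\rceil$ vertices such that
$$\operatorname{dist}(x,\mathcal S)\le C\lambda(x)\qquad\text{for all }x\in\partial.\tag{9}$$

*Step 2: bad boxes.* For dyadic $r$, tile $\mathbb Z^d$ by boxes $Q$ of side $r$. Let $Q'$ and $Q''$ be the neighbourhoods of $Q$ of radii $r$ and $C_*r$. Call $Q$ *good* if
$$T_{Q''}(z,z')\ge g(z'-z)-\tfrac12r^{2/3}\quad\text{for all }z,z'\in Q'',$$
$$T_{Q''}(z,z')\le g(z'-z)+\tfrac12r^{2/3}\quad\text{for all }z,z'\in Q'.$$
Take $C_*$ large. Then the first condition forces any path from $Q'$ that leaves $Q''$ to weigh more than all the upper bounds in the second condition. This has two consequences.

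- If $Q$ is good, then $T=T_{Q''}$ on $Q'\times Q'$. Hence every $x$ with $\lambda(x)>1$ lies in a bad box of side at least $\lambda(x)/2$.
- If $|T(z,z')-g(z'-z)|\le\frac12r^{2/3}$ throughout $Q''$, then $Q$ is good. Hence $\mathbb P(Q\text{ is bad})\le Ce^{-cr^{1/3}}$ by (F3).

Fix a large constant $r_*$. Let $b_r$ be the number of bad $r$-boxes that meet $\partial$ and lie within distance $Cr$ of $\mathcal S$. By (9),
$$\#\partial\le Cr_*^dn+\sum_{r\ge r_*}r^db_r.\tag{10}$$
By Borel–Cantelli, for large $n$ we have $b_r=0$ for all $r>(\log n)^4$.

*Step 3: few bad boxes lie near any connected set.* Let $r_*\le r\le(\log n)^4$, and put $R=r^{d+1}$ and $k=\lceil n/R\rceil$. A connected set of $n$ vertices containing $0$ meets a connected family of at most $Ck$ boxes of side $R$. There are at most $e^{Ck}$ such families. Each family is within distance $Cr$ of at most $CR^dk$ boxes of side $r$.

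Among any $k$ boxes of side $r$, at least $ck$ have disjoint neighbourhoods $Q''$. So the probability that some family has $k$ bad $r$-boxes nearby is at most
$$(CR^d)^k\big(Ce^{-cr^{1/3}}\big)^{ck}\le e^{-k}\le e^{-\sqrt n},$$
provided $r_*$ and $n$ are large. Thus almost surely, for all large $n$, we have $b_r\le2n/r^{d+1}$ for all $r\ge r_*$. Now (10) gives $\#\partial\le Cn$. ∎

### Part (b)

Almost surely, for large $t$, we have $\lambda(x)\le\lambda_*:=C\log t$ for all $x$ with $g(x)\le2t$. Let $x$ belong to a hole. By (F1), $g(x)=(1+o(1))t$.

Suppose $f(x)>t+C'\lambda_*$, with $C'$ large. Follow a lattice path from $x$ to infinity within bounded distance of the outward ray. Fix a small $\delta$. Every vertex $x+y$ of this path has $f(x+y)>t$:

- for $|y|\le C_\delta\lambda_*$, by (7);
- for $C_\delta\lambda_*\le|y|\le|x|/C_\delta$, by Theorem 2;
- for larger $|y|$, by (F1).

This contradicts the boundedness of the hole. ∎

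### Part (c)

Let $\mathcal H$ be a hole and let $x\in\mathcal H$. Fix a small $\delta$, and put $R=C''\lambda_*$ with $C''$ large. By Theorem 2, (7) and part (b),
$$|f(x+y)-t-\nabla g(x)\cdot y|\le2\delta R\qquad(|y|\le R).\tag{11}$$
Use orthonormal coordinates $(y_1,y_2)$ centred at $x$, with $\nabla g(x)$ pointing upward. Call the part of the disc $|y|\le R$ where $|\nabla g(x)\cdot y|\le3\delta R$ the *strip*. By (11) and part (b), all points of $\mathcal H$ in the disc lie in the strip. Points of the disc above the strip lie outside $B(t)\cup\mathcal H$.

Suppose $\mathcal H$ leaves the disc. Then it contains a path $\pi$ in the strip from $x$ to, say, the line $y_1=R/2$. Start at a vertex of $\pi$ with $y_1=R/4+O(1)$, and follow a lattice path upward until it is above the strip. Let $w$ be the vertex just after its last visit to $\mathcal H$. Then $w\in B(t)$.

Follow the geodesic from $w$ toward $0$ until it first reaches distance $R/10$ from $w$, at a vertex $z$. This geodesic lies in $B(t)$. By (7), $f(z)\le t-cR$, so by (11) the vertex $z$ is below the strip.

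The geodesic and the upward path from $w$ together cross the strip from bottom to top. They stay within $R/8<y_1<3R/8$ and avoid $\mathcal H$. By planarity they must meet $\pi\subset\mathcal H$, a contradiction. So $\mathcal H$ has diameter at most $2R$. ∎

## Appendix: laws satisfying (A)

Let $f=e^{-\psi}$ be the density, $F$ the distribution function, and $m$ the hazard rate of the standard Gaussian. Recall that $0<m'<1$, and that $m(z)=z+O(1/z)$ as $z\to\infty$. The increasing transport $\varphi$ satisfies, almost everywhere,
$$\varphi'(z)=m(z)\,\frac{1-F}{f}(\varphi(z))=m(-z)\,\frac Ff(\varphi(z)),\qquad\varphi''=-z\varphi'+\psi'(\varphi)\,\varphi'^2.$$
We must bound $\varphi''$ from above.

*Log-concave densities.* The ratio $(1-F)/f$ is nonincreasing, so the first formula gives $\varphi''\le C$ for $z\ge0$. For $z\le0$, concavity of $\log F$ and the bound $F(\varphi(z))\le\frac12e^{-z^2/2}$ give $(f/F)(\varphi(z))\ge c(1+z^2)$. So $\varphi'\le C/(1+|z|)$. Since $\psi'(\varphi)$ is bounded above there, $\varphi''\le C$.

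*Gamma laws.* As $z\to-\infty$, we have $\varphi'=O(|z|\varphi)$ and $\varphi''=O(z^2\varphi)\to0$. As $z\to\infty$, we have $\varphi\asymp z^2$, $\varphi'=O(z)$, and $(\psi'(1-F)/f)(\varphi)=1+O(\varphi^{-2})$. Hence $\varphi''=\varphi'\cdot O(1/z)=O(1)$.

## References

- [AB] S. Armstrong, A. Bou-Rabee, *Fluctuation bounds for rotationally invariant first-passage percolation*, arXiv:2610.42124.
- [AD] A. Auffinger, M. Damron, *Differentiability at the edge of the percolation cone and related results in first-passage percolation*, Probab. Theory Related Fields 156 (2013).
- [ADH] A. Auffinger, M. Damron, J. Hanson, *50 Years of First-Passage Percolation*, AMS, 2017.
- [Al] K. S. Alexander, *Approximation of subadditive functions and convergence rates in limiting-shape results*, Ann. Probab. 25 (1997).
- [BaD] Y. Bakhtin, D. Dow, *Differentiability of limit shapes in continuous first passage percolation models*, preprint, 2024.
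- [BD] M. Boué, P. Dupuis, *A variational representation for certain functionals of Brownian motion*, Ann. Probab. 26 (1998).
- [BK] J. van den Berg, H. Kesten, *Inequalities with applications to percolation and reliability*, J. Appl. Probab. 22 (1985).
- [CD] J. T. Cox, R. Durrett, *Some limit theorems for percolation processes with necessary and sufficient conditions*, Ann. Probab. 9 (1981).
- [DGLS] M. Damron, J. Gold, W.-K. Lam, X. Shen, *On the number and size of holes in the growing ball of first-passage percolation*, arXiv:2205.09733.
- [DHL] M. Damron, J. Hanson, W.-K. Lam, *The size of the boundary in first-passage percolation*, Ann. Appl. Probab. 28 (2018).
- [Eh] A. Ehrhard, *Symétrisation dans l'espace de Gauss*, Math. Scand. 53 (1983).
- [JRS] C. Janjigian, F. Rassoul-Agha, T. Seppäläinen, *Differentiability of the shape function in the planar corner growth model*, arXiv:2611.33433.
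- [Ke] H. Kesten, *Aspects of first passage percolation*, Lecture Notes in Math. 1180, Springer, 1986.
- [MRS] F. Manin, É. Roldán, B. Schweinhart, *Topology and local geometry of the Eden model*, arXiv:2005.12349.
- [OAI] OpenAI, *Strict convexity and differentiability of the planar exponential first-passage limit shape*, manuscript, 2026.
- [Pr] A. Prékopa, *On logarithmic concave measures and functions*, Acta Sci. Math. (Szeged) 34 (1973).
- [Ta] M. Talagrand, *Concentration of measure and isoperimetric inequalities in product spaces*, Publ. Math. IHÉS 81 (1995).
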